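\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}

\newcommand{\STAB}{\mathrm{STAB}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Oh}{\mathcal{O}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The independent set polytope of graphs with no long induced paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $H$-free if none of its induced subgraphs is isomorphic to $H$. We prove that the independent set polytopes of $H$-free graphs have extended formulations of polynomial size if and only if every component of $H$ is a path. For these $H$ we also give a fully polynomial randomized approximation scheme for counting independent sets, with arbitrary nonnegative vertex activities, and a clique--stable set separator of polynomial size.

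The formulation and the counting scheme come from one structural theorem. Every graph with no long induced path has a polynomial-size list of vertex deletions, each acting on one connected set, such that any independent set can be isolated using only deletions from the list.
\end{abstract}

\section{Introduction}
Let $G$ be a graph with $n$ vertices. Its \emph{independent set polytope} $\STAB(G)$ is the convex hull of the characteristic vectors of its independent sets. The \textsc{Max Weight Independent Set} problem (\textsc{MWIS}) asks to maximize a linear function over this polytope. An \emph{extended formulation} of $\STAB(G)$ is a linear system, possibly with extra variables, whose solution set projects onto $\STAB(G)$. The least number of inequalities in such a system is the \emph{extension complexity} $\xc(\STAB(G))$.

For nonnegative activities $\lambda=(\lambda_v)_{v\in V(G)}$, the \emph{partition function} is $Z(G,\lambda)=\sum_I\prod_{v\in I}\lambda_v$, where $I$ ranges over the independent sets. An \emph{FPRAS} is a randomized algorithm that, with probability at least $3/4$, computes a given quantity within a factor $1\pm\varepsilon$, in time polynomial in the input size and $1/\varepsilon$.

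In general graphs $\xc(\STAB(G))$ can be superpolynomial~\cite{FMPTW}, and $Z(G,\lambda)$ has no FPRAS unless $\mathsf{RP}=\mathsf{NP}$~\cite{Sly}. We ask which forbidden induced subgraphs change this. We write $P_t$ for the path on $t$ vertices, and call a graph a \emph{linear forest} if all its components are paths.

\paragraph*{State of the art.}
Alekseev~\cite{Alekseev82} showed that \textsc{MWIS} is \textsf{NP}-hard in $H$-free graphs unless each component of $H$ is a path or a subdivided claw. In all remaining cases there is a quasipolynomial algorithm~\cite{GL,PPR,GLMPPR}. Polynomial algorithms have been published for $P_5$-free~\cite{LVV} and $P_6$-free graphs~\cite{GKPP}, and for $P_7$-free graphs of bounded clique number~\cite{CCKPR}. Abrishami, Chudnovsky, Dibek, Pilipczuk, and Rz\k{a}\.zewski~\cite{ACDPR} gave one for all the remaining $H$ when a biclique is excluded as a subgraph. Chudnovsky and Rz\k{a}\.zewski~\cite{CR} then showed that excluding an induced biclique is enough.

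A fast optimization algorithm need not give a small linear program. In line graphs \textsc{MWIS} is the matching problem, and yet Rothvoss~\cite{Rothvoss} proved that the matching polytope has exponential extension complexity. For $P_t$-free graphs, the branching algorithm of~\cite{PPR} gives extended formulations, and computes $Z(G,\lambda)$, in time $n^{\Oh(\log^2n)}$. An FPRAS is known for claw-free graphs~\cite{Matthews} and for (fork, odd hole)-free graphs~\cite{DJMV}. We know of no polynomial bound on the extension complexity, and of no FPRAS, for $P_t$-free graphs with $t\geq7$.

Yannakakis~\cite{Yannakakis} found a combinatorial obstacle to small formulations. A \emph{clique--stable set separator} is a family of vertex sets such that, whenever a clique $K$ and an independent set $I$ are disjoint, some member contains $K$ and avoids $I$. A small formulation yields a small separator, and some graphs have no separator of polynomial size~\cite{Goos}. Polynomial separators are known for graphs that exclude both $P_t$ and its complement~\cite{BLT14}, and for $P_5$-free graphs they follow from~\cite{LVV}.

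\paragraph*{Our results.}
We settle the polyhedral question for every $H$.

\begin{theorem}\label{thm:xc}
Let $H$ be a fixed graph. If $H$ is a linear forest, then an extended formulation of $\STAB(G)$ of polynomial size can be computed in polynomial time for every $H$-free graph $G$. Otherwise there are arbitrarily large $H$-free graphs $G$ with $\xc(\STAB(G))\geq2^{\Omega(n^{1/3})}$.
\end{theorem}

The lower bound follows quickly from~\cite{Rothvoss}; the work lies in the upper bound. The same construction allows approximate counting.

\begin{theorem}\label{thm:fpras}
For every fixed $t$ there is an FPRAS for $Z(G,\lambda)$, where $G$ is $P_t$-free and the activities are nonnegative rationals given in binary. The same holds for the sum restricted to independent sets of a size given in the input.
\end{theorem}

\begin{corollary}\label{cor:cs}
For every fixed $t$, every $P_t$-free graph has a clique--stable set separator of polynomial size.
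\end{corollary}

Theorem~\ref{thm:xc} also gives a polynomial algorithm for \textsc{MWIS} in $P_t$-free graphs. We obtain nothing for graphs that exclude only a subdivided claw. Our proof uses compactness, so the degrees of the polynomials, which depend only on $t$, are not explicit.

Theorems~\ref{thm:xc} and~\ref{thm:fpras} rest on a structural statement. A \emph{move} is a pair $(C,S)$ where $G[C]$ is connected, $|C|\geq2$, and $\emptyset\neq S\subseteq C$. Its \emph{children} are the vertex sets of the components of $G[C\setminus S]$, and applying the move replaces $C$ with its children. The move is \emph{$I$-safe} if $S\cap I=\emptyset$. A family $\cM$ of moves \emph{$I$-safely splits} a set $C$ into a collection of sets if this collection arises from $\{C\}$ by a sequence, possibly empty, of $I$-safe moves from $\cM$.

\begin{theorem}\label{thm:moves}
For every fixed $t$ there is a polynomial-time algorithm that, given a $P_t$-free graph $G$, outputs a family $\cM$ of moves with the following property. For every independent set $I$, the family $\cM$ $I$-safely splits each component of $G$ into singletons.
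\end{theorem}

\paragraph*{Our techniques.}
Fix $I$. Informally, a set is \emph{cheap} if it lies in a set that has a description with boundedly many vertices as parameters and that contains boundedly many vertices of $I$. This follows the \emph{containers} of Abrishami, Chudnovsky, Pilipczuk, Rz\k{a}\.zewski, and Thomass\'e~\cite{ACPRT}. The proof of Theorem~\ref{thm:moves} has four steps.

First, a very expensive set contains many pairwise anticomplete expensive subsets (Theorem~\ref{thm:anti}). In particular, cliques are cheap.

Second, a very expensive set contains two vertices that can be separated by a cheap set (Lemma~\ref{lem:sep}).

Third, we split the graph recursively while keeping the boundary of the current piece cheap. As in~\cite{ACDPR}, some steps serve only to cut down a boundary that has grown too much. Each such step creates a new boundary, which may need the same treatment. Every level of this nesting lengthens an induced path, so there are at most $t$ levels.

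Fourth, we make the pieces nested. The dynamic programming over containers in~\cite{ACPRT,CMPPR} stores optimal partial solutions and reuses them in other, overlapping, parts of the graph. This has no evident counterpart in a linear program or in counting. We avoid it by a closure operation (Lemma~\ref{lem:closure}), which makes every piece exactly describable and contained in its parent.

Several ideas are borrowed. Induced paths are grown in the manner of Gy\'arf\'as~\cite{Gyarfas}. Subadditive measures, the word \emph{coherent}, and the argument in Case~1 of Lemma~\ref{lem:heavy} come from work on the Erd\H{o}s--Hajnal conjecture~\cite{BLT15,LPSS}. (That conjecture was recently proved for paths~\cite{Nguyen,HZZ}; we do not use this.) Picking a vertex whose first neighbor in $I$ comes late is modeled on the counting of maximal independent sets in graphs with no large induced matching~\cite{Farber,Alekseev91}. Hajebi and Spirkl~\cite{HS} proved counterparts of Lemmas~\ref{lem:robust} and~\ref{lem:sep} for graphs with no large induced biclique, with the independence number in place of our cost. The second half of the appendix adapts the sampling argument for $\varepsilon$-nets~\cite{HW}.

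\section{Preliminaries}
Throughout, $t\geq3$ is fixed, $G$ is a $P_t$-free graph, and $I$ is an independent set of $G$. For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and all vertices with a neighbor in $X$, and $N(X)=N[X]\setminus X$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. A set $X$ is \emph{connected} if it is nonempty and $G[X]$ is connected. The \emph{components} of $X$ are its maximal connected subsets.

\subparagraph{Simple sets and cost.}
Fix a linear order on $V(G)$. An \emph{expression} is built from initial segments of this order, the empty one included, using $\cup$, $\cap$, $\setminus$, and $N(\cdot)$. Its size is the number of occurrences of initial segments and of $N$. A set is \emph{$c$-simple} if it is the value of an expression of size at most $c$. Single vertices are $2$-simple. For fixed $c$, all $c$-simple sets can be listed in polynomial time. Put
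\[
\cost(W)=\min\{c+|D\cap I| \;:\; D\text{ is $c$-simple and }W\subseteq D\}.
\]
The cost depends on $I$. It is monotone and subadditive, $\cost(\emptyset)=1$, and
\begin{equation}\label{eq:anchor}
\cost(N[X])\leq5|X|+1\qquad\text{for every }X\subseteq I.
\end{equation}
A \emph{gauge} is a monotone subadditive function $\kappa\colon2^{V(G)}\to\mathbb N$ with $\kappa(W)\leq\cost(W)$ for all $W$. The cost is itself a gauge. Section~\ref{sec:anti} proves the following.

\begin{theorem}\label{thm:anti}
For all $r,a$ there is $b$, depending only on $t,r,a$, such that for every gauge $\kappa$, every set $Z$ with $\kappa(Z)>b$ contains $r$ pairwise anticomplete sets $W$ with $\kappa(W)>a$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:cs}]
A clique $K$ has no two anticomplete nonempty subsets, so $\cost(K)\leq b$ for the constant $b$ given by $r=2$ and $a=1$. Hence the sets $D\setminus J$, with $D$ being $b$-simple and $|J|\leq b$, form a separator.
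\end{proof}

\subparagraph{Avoiding common neighbors.}
The next lemma does not involve the cost. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:sample}
For all $h,m$ there are $r,p$, depending only on $t,h,m$, with the following property. Let $W_1,\dots,W_r$ be pairwise anticomplete. For each $i$, let $\cT_i$ be a family of nonempty subsets of $W_i$ of size at most $h$. Suppose that for each $i$ and each $X\subseteq I$ with $|X|\leq p$, some member of $\cT_i$ is disjoint from $N[X]$. Then there are $m$ sets, taken from distinct families, such that no vertex of $I$ has neighbors in two of them.
\end{lemma}

\section{Expensive sets: Proof of Theorem~\ref{thm:anti}}\label{sec:anti}
Suppose that the theorem fails for some $r,a$, and for every $b$ choose a counterexample $(G_b,I_b,\kappa_b,Z_b)$. To avoid a long hierarchy of constants we pass to the ultraproduct.

Fix a nonprincipal ultrafilter on $\mathbb N$. In this section a \emph{vertex}, a \emph{set}, a \emph{number}, or a \emph{gauge} is a sequence of such objects, one for each $b$. Operations act coordinatewise, and a relation holds if it holds for almost all $b$. We drop the index $b$. The resulting graph $G$ has no induced $P_t$, and $I$ is independent. A \emph{constant} is an ordinary integer. A number is \emph{bounded} if it is at most some constant, and a set is \emph{simple} if it is $c$-simple for some constant $c$. Simple sets are closed under $\cup,\cap,\setminus,N(\cdot)$.

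Let $\gamma$ be any gauge. A set $W$ is \emph{small} if $\gamma(W)$ is bounded, and \emph{large} otherwise. A vertex $v$ is \emph{heavy} for $W$ if $N(v)\cap W$ is large, and \emph{light} for $W$ otherwise. We use three facts.
\begin{enumerate}
\item[(F1)] Subsets and finite unions of small sets are small. Single vertices and simple sets disjoint from $I$ are small. By~\eqref{eq:anchor}, so is $N[X]$ for every $X\subseteq I$ of bounded size.
\item[(F2)] If a coordinatewise defined function is bounded at each vertex of a set, then one constant bounds it on the whole set. Indeed, consider a vertex at which it is maximum.
\item[(F3)] Let $Y$ be large and disjoint from $B$. Suppose that $Y\subseteq N(B)$ and every vertex of $B$ is light for $Y$. Then $B$ has an initial segment $D$ such that both $Y\cap N(D)$ and $Y\setminus N(D)$ are large.
\end{enumerate}
For (F3), take the shortest initial segment with $\gamma(Y\cap N(D))\geq\gamma(Y)/2$. Its last vertex is light, so this value exceeds $\gamma(Y)/2$ by a bounded amount. In the same way, some initial segment of $V(G)$ splits any given large set into two large sets.

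A set is \emph{coherent} if it is large and has no two anticomplete large subsets. Large subsets of a coherent set are coherent. A large set with no coherent subset contains any constant number of pairwise anticomplete large sets. So our counterexample contains a set that is coherent for $\kappa$, and we aim to show that this is impossible.

Let $r_0$ be such that every $2$-coloring of the pairs from $\{1,\dots,r_0\}$ has a monochromatic set of size $t$.

\begin{lemma}\label{lem:heavy}
Let $Z_1,\dots,Z_{r_0}$ be disjoint large subsets of a coherent set. Then for some $i<j$, some vertex of $Z_j$ is heavy for $Z_i$.
\end{lemma}
\begin{proof}
Suppose not. Consider the pairs $i<j$ one by one. If there are large sets $X\subseteq Z_i$ and $Y\subseteq Z_j$ such that all vertices of $X$ are light for $Y$, replace $Z_i,Z_j$ with $X,Y$ and call the pair \emph{sparse}. Otherwise call it \emph{dense}. Both properties survive later replacements. Keep $t$ sets whose pairs are all of one kind, and rename them $Z_1,\dots,Z_t$ in the same order.

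\emph{Case 1: all pairs are sparse.} Now every vertex of each set is light for all the other sets. Put $X_1=Z_1$ and call the other sets \emph{unused}. Suppose that $i<t$ and we have a large set $X_i$, and let $\theta$ be half of the least value $\gamma(Y)$ of an unused set $Y$. By coherence, $Y\setminus N(X_i)$ is small for every unused $Y$. So there is a shortest initial segment $D_i$ of $X_i$ such that $\gamma(Y\cap N(D_i))\geq\theta$ for some unused $Y$. Put $X_{i+1}=Y\cap N(D_i)$ and declare $Y$ used. For every other unused $Y'$, the value $\gamma(Y'\cap N(D_i))$ exceeds $\theta$ by at most a bounded amount. Replace $Y'$ with the large set $Y'\setminus N(D_i)$.

Finally put $D_t=X_t$. The sets $D_1,\dots,D_t$ are disjoint, $D_{i+1}\subseteq N(D_i)$, and $D_i$ is anticomplete to $D_j$ for $j\geq i+2$. Walking back from a vertex of $D_t$ gives an induced $P_t$.

\emph{Case 2: all pairs are dense.} Let $X\subseteq Z_i$ be large, and let $Y_j\subseteq Z_j$ be large for some indices $j>i$. Then some vertex of $X$ is heavy for all these $Y_j$. Indeed, otherwise (F2) gives a constant $c$ such that every $v\in X$ has $\gamma(N(v)\cap Y_j)\leq c$ for some $j$. Then a large subset of $X$ is light for one $Y_j$, contrary to density.

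Let $\prec$ be any linear order on $\{1,\dots,t\}$. Choose vertices $v_i\in Z_i$ in the order $\prec$, taking $v_i$ heavy for every not yet treated $Z_j$ with $j>i$. Replace each such $Z_j$ with $Z_j\cap N(v_i)$, and replace each not yet treated $Z_j$ with $j<i$ with $Z_j\setminus N(v_i)$. These sets stay large, the latter because $v_i$ is light for $Z_j$. In the end, for $i<j$, the vertices $v_i$ and $v_j$ are adjacent exactly when $i\prec j$.

For a suitable $\prec$ they induce a path. To see this, give the $s$-th vertex of $P_t$ the coordinates $(s,-s)$ if $s$ is even and $(s-2,-s-2)$ if $s$ is odd. Two vertices are consecutive exactly when both coordinates order them in the same way.
\end{proof}

\begin{lemma}\label{lem:tails}
Let $Z_1,\dots,Z_{r_0}$ be disjoint large subsets of a coherent set, and let $A_i\supseteq Z_i$ be simple. Then for some $j$, the set of vertices of $Z_j$ with a neighbor in $I\cap(A_1\cup\dots\cup A_{j-1})$ is large.
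\end{lemma}
\begin{proof}
Otherwise delete these small sets and apply Lemma~\ref{lem:heavy} to what remains. We get $i<j$ and a remaining vertex $v\in Z_j$ such that $N(v)\cap A_i$ is large. But this set is simple and disjoint from $I$, contrary to (F1).
\end{proof}

The next lemma produces a new large set from a coherent one.

\begin{lemma}\label{lem:step}
Let $R$ be simple and let $Z\subseteq R$ be coherent for $\gamma$. Then there are a vertex $k\in Z$ and a set $Z^*\subseteq R\setminus N[k]$ such that $Z^*$ is large for the gauge $\cost$, and any two vertices of $Z^*$, equal or not, have a common neighbor in $I\cap R\cap N(k)$.
\end{lemma}
\begin{proof}
Suppose not. A \emph{stage} is a triple $(A,B,Y)$ such that $A,B$ are disjoint simple subsets of $R$, the set $Y\subseteq Z\cap A$ is large, and every vertex of $Y$ has a neighbor in $I\cap B$. A stage exists: cut $R$ into $r_0$ intervals of the order, each with a large part of $Z$, and apply Lemma~\ref{lem:tails}.

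\begin{claim}
For every stage $(A,B,Y)$ there is a simple set $D\subseteq B$ such that both $Y\cap N(D)$ and $Y\setminus N(D)$ are large.
\end{claim}

\noindent\emph{Proof of Claim.}
Vertices of $I$ are light for every set. So repeated use of (F3) gives initial segments $\emptyset=J_0\subset J_1\subset\dots\subset J_{r_0}$ of $I\cap B$ such that all sets $Y_i=(Y\cap N(J_i))\setminus N(J_{i-1})$ are large. By Lemma~\ref{lem:heavy} there are $i<j$ and $k\in Y_j$ such that $Y'=Y_i\cap N(k)$ is large. Put $B'=B\setminus N[k]$. As $k$ has no neighbor in $J_i$, every vertex of $Y'$ has a neighbor in $I\cap B'$.

If some $d\in B'$ makes both $Y'\cap N(d)$ and $Y'\setminus N(d)$ large, take $D=\{d\}$. Otherwise (F2) gives a constant $c$ such that, for every $d\in B'$, one of these two sets has gauge at most $c$. Let
\[
Z^*=\{d\in B' : \gamma(Y'\setminus N(d))\leq c\}.
\]
Every vertex of $B'\setminus Z^*$ is light for $Y'$.

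For $d,d'\in Z^*$, the simple set $R\cap N(k)\cap N(d)\cap N(d')$ contains all but a small part of $Y'$. By (F1) it meets $I$. Since we assumed that the lemma fails, $\cost(Z^*)$ is bounded. So $Z^*$ lies in a simple set $S$ such that $S\cap I$ has bounded size. The set $Y''=Y'\setminus N[S\cap I]$ is large, and each of its vertices has a neighbor in $B'\setminus S$. All vertices of $B'\setminus S$ are light for $Y''$. Now (F3) gives the required $D$ as an initial segment of the simple set $B'\setminus S$. \hfill$\lrcorner$

\medskip
Let $(A,B,Y)$ be a stage. With $D$ as in the claim, $(A,B,Y\setminus N(D))$ is again a stage. Repeating, we find simple sets $D^1,\dots,D^{r_0}\subseteq B$ such that each of the disjoint simple sets
\[
A^i=(A\cap N(D^i))\setminus N(D^1\cup\dots\cup D^{i-1})
\]
contains a large part of $Y$. Apply Lemma~\ref{lem:tails} to these parts. It gives an index $j$ and a large subset $\widehat Y$ of $Y\cap A^j$. For $D=D^1\cup\dots\cup D^{j-1}$, the triple $(A\setminus N(D),\,A\cap N(D),\,\widehat Y)$ is a stage.

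Hence there are stages $(A_i,B_i,Y_i)$ and nonempty sets $D_i\subseteq B_i$, for $1\leq i\leq t$, with $B_{i+1}=A_i\cap N(D_i)$ and $A_{i+1}=A_i\setminus N(D_i)$. The sets $D_i$ are disjoint and $D_{i+1}\subseteq N(D_i)$. For $j\geq i+2$ we have $D_j\subseteq A_{i+1}$, so $D_j$ is anticomplete to $D_i$. Walking back from a vertex of $D_t$ gives an induced $P_t$, a contradiction.
\end{proof}

We can now finish the proof. First note that, for $Z^*$ as in Lemma~\ref{lem:step}, every subset of $Z^*$ that is large for $\cost$ has a subset that is coherent for $\cost$. Otherwise it contains as many pairwise anticomplete large sets as we like. By (F1), none of them lies in $N[X]$ for a set $X\subseteq I$ of bounded size. Apply Lemma~\ref{lem:sample} coordinatewise, with $h=1$, $m=2$, and the families of all singletons in these sets. It gives two vertices of $Z^*$ with no common neighbor in $I$, which is impossible.

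Let $R_1=V(G)$, and let $Z_1$ be coherent for $\kappa$. For $j=1,\dots,t$ do the following.
\begin{itemize}
\item Apply Lemma~\ref{lem:step} to $R_j$ and $Z_j$, with the gauge $\kappa$ if $j=1$ and $\cost$ otherwise. This gives $k_j\in Z_j$ and $Z_j^*$.
\item If $j=1$, put $R_2=R_1\setminus N[k_1]$. If $j\geq2$, then $k_j\in Z_{j-1}^*$, so we may choose a vertex $y_{j-1}\in I\cap R_{j-1}\cap N(k_{j-1})\cap N(k_j)$. Put $R_{j+1}=R_j\setminus(N[k_j]\cup N[y_{j-1}])$.
\item By (F1), the set $Z_j^*\cap R_{j+1}$ is large for $\cost$. Let $Z_{j+1}$ be a subset of it that is coherent for $\cost$.
\end{itemize}
The vertices $k_j$ and $y_j$ lie in $R_j$, so they are outside $N[k_i]$ for all $i<j$. The vertex $k_j$ is also outside $N[y_i]$ for $i\leq j-2$. The vertices $y_j$ lie in the independent set $I$. Therefore $k_1,y_1,k_2,y_2,\dots,k_t$ is an induced path. This contradiction proves Theorem~\ref{thm:anti}.

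\section{Cheap separators}\label{sec:sep}
We return to finite graphs. All constants below depend only on $t$ and on the parameters named in the statements.

\begin{lemma}\label{lem:scatter}
For all $h,m,a$ there are $b,c$ with the following property. Let $\kappa$ be a gauge and let $\kappa(Z)>b$. Let $\cT$ be a family of nonempty subsets of $Z$ of size at most $h$, such that every $W\subseteq Z$ with $\kappa(W)>a$ contains a member of $\cT$. Then $\cT$ has pairwise anticomplete members $T_1,\dots,T_m$ such that the set $\bigcup_{i\neq j}(N[T_i]\cap N[T_j])$ has cost at most $c$.
\end{lemma}
\begin{proof}
Take $r,p$ from Lemma~\ref{lem:sample}. For large enough $b$, Theorem~\ref{thm:anti} gives pairwise anticomplete sets $W_1,\dots,W_r\subseteq Z$ with $\kappa(W_i)>a+5p+1$. By~\eqref{eq:anchor}, for every $X\subseteq I$ with $|X|\leq p$ the set $W_i\setminus N[X]$ contains a member of $\cT$. Lemma~\ref{lem:sample} now gives $T_1,\dots,T_m$. The union in the statement is disjoint from $I$, and it has an expression whose size is bounded in terms of $h$ and $m$.
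\end{proof}

A set \emph{hits} a family of tuples of vertices if it contains an entry of every tuple.

\begin{lemma}\label{lem:robust}
For all $\ell,q$ there are $h,b,c$ with the following property. Let $\cQ$ be a family of $\ell$-tuples of vertices that is hit by no set of cost at most $b$. Then there are a subfamily $\cQ'\subseteq\cQ$ with $1\leq|\cQ'|\leq h$ and a set $S$ of cost at most $c$ such that, for every set $X$ of at most $q$ vertices outside $S$, some tuple of $\cQ'$ has no entry in $N[X]$.
\end{lemma}
\begin{proof}
By induction on $i=0,\dots,\ell$ we find constants $h_i,b_i,c_i$ for which the statement holds when only the first $i$ entries have to avoid $N[X]$. Call a subfamily as in this statement \emph{$i$-robust}. For $i=0$, let all three constants be $1$. Then $\cQ$ is nonempty and any single tuple will do.

Let $i\geq1$. Define $\kappa(W)$ as the least cost of a set that hits all tuples of $\cQ$ whose $i$-th entry lies in $W$. This is a gauge. Let $\cT$ consist of the sets of $i$-th entries of the $(i-1)$-robust subfamilies of $\cQ$. By induction, every $W$ with $\kappa(W)>b_{i-1}$ contains a member of $\cT$. For large enough $b_i$, Lemma~\ref{lem:scatter} applies to $Z=V(G)$ with $m=q+1$. It gives sets $T_1,\dots,T_{q+1}$, which come from $(i-1)$-robust subfamilies $\cQ_j$ with associated sets $S_j$.

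Let $\cQ'=\bigcup_j\cQ_j$, and let $S$ be the union of all $S_j$ and of $\bigcup_{j\neq j'}(N[T_j]\cap N[T_{j'}])$. A vertex outside $S$ lies in at most one set $N[T_j]$. So for $X$ as in the statement, some $T_j$ is disjoint from $N[X]$. Some tuple of $\cQ_j$ has its first $i-1$ entries outside $N[X]$, and its $i$-th entry lies in $T_j$.
\end{proof}

\begin{lemma}\label{lem:sep}
There is a constant $M$ with the following property. Let $X,Y$ be disjoint sets with $\cost(Y)>M$. Then there are distinct nonadjacent vertices $y,y'\in Y$ and a set $S$ with $\cost(S)\leq M$ such that no connected subset of $X\setminus S$ contains both a neighbor of $y$ and a neighbor of $y'$.
\end{lemma}
\begin{proof}
Take $h,b,c$ from Lemma~\ref{lem:robust} with $\ell=t$ and $q=t^2$, and put $m=2t^3h+1$. Apply Lemma~\ref{lem:scatter} to the cost and to the singletons of $Y$. For large enough $M$ we get pairwise nonadjacent vertices $y_1,\dots,y_m\in Y$ and a set $S_0$ such that every vertex outside $S_0$ has at most one neighbor among them. The cost of $S_0$ is at most a constant $c_0$. Take $M\geq b+c_0+m^2c$, and suppose that the lemma fails.

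Process the pairs $e=\{i,j\}$ of indices in some order. Let $\cQ_e$ consist of the interiors of those induced $y_i$--$y_j$ paths whose interior lies in $X$ and avoids $S_0$ and the sets $S_f$ of all earlier pairs $f$. Write these interiors as $t$-tuples, repeating entries if necessary. No set of cost at most $b$ hits $\cQ_e$, since together with $S_0$ and the earlier sets $S_f$ it would be a set $S$ as required. Lemma~\ref{lem:robust} gives a subfamily $\cQ'_e$ and a set $S_e$. At most $ht$ of the vertices $y_1,\dots,y_m$ have a neighbor in a tuple of $\cQ'_e$.

Choose indices $i_1,\dots,i_t$ independently and uniformly at random, and let $e_s=\{i_s,i_{s+1}\}$. With probability at least $1-t^2/m-t^3h/m>0$, the indices are distinct and no $y_{i_{s'}}$ with $s'\notin\{s,s+1\}$ has a neighbor in a tuple of $\cQ'_{e_s}$. Fix such indices.

Go through the pairs $e_1,\dots,e_{t-1}$ in the reverse of the order in which they were processed, choosing one tuple from each $\cQ'_{e_s}$. The tuples chosen before the one for $e_s$ use at most $t^2$ vertices, all outside $S_{e_s}$. So the new tuple can be chosen anticomplete to them. The chosen tuples and $y_{i_1},\dots,y_{i_t}$ form an induced path with more than $t$ vertices, a contradiction.
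\end{proof}

\section{Building the moves: Proof of Theorem~\ref{thm:moves}}
A \emph{frame} is a pair $(A,T)$ of disjoint sets with $A$ connected. Relative to a frame, for a connected set $X\subseteq A$ define:
\begin{itemize}
\item the \emph{shadow} $O(X)$, which is the union of the components of $(A\cup T)\setminus N[X]$ that meet $T$;
\item the \emph{zone} $U(X)=A\setminus N[O(X)]$, which contains $X$.
\end{itemize}
Call $X$ \emph{closed} if every vertex of $N(X)\cap A$ has a neighbor in $O(X)$. The set $A$ is closed. For connected sets $X,X'\subseteq A$, the definitions give
\begin{equation}\label{eq:shadow}
N(O(X))\cap(A\cup T)\subseteq N(X),\qquad\text{and}\qquad X'\subseteq U(X)\ \Longrightarrow\ O(X)\subseteq O(X').
\end{equation}

\begin{lemma}\label{lem:closure}
The following hold in every frame $(A,T)$.
\begin{enumerate}
\item[(a)] If $K\subseteq A$ is connected and $X'$ is a component of $U(K)$, then $X'$ is closed and $N(X')\cap(A\cup T)\subseteq N(K)$.
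\item[(b)] Let $X$ be closed, and let $\cK$ be a family of pairwise anticomplete connected subsets of $X$. Then every component of $X\cap\bigcup_{K\in\cK}U(K)$ is a component of $U(K)$ for some $K\in\cK$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The set $X'$ is anticomplete to $O(K)$. So a vertex of $N(X')\cap T$ is not in $O(K)$, and hence lies in $N(K)$. A vertex of $N(X')\cap A$ lies neither in $U(K)$ nor in $O(K)$, so it has a neighbor in $O(K)$. By~\eqref{eq:shadow} it lies in $N(K)$, and $O(K)\subseteq O(X')$. Thus $X'$ is closed.

(b) For $K\in\cK$ we have $O(X)\subseteq O(K)$. As $X$ is closed, $U(K)$ avoids $N(X)$. So each component of $U(K)$ lies inside $X$ or is disjoint from it.

Let $\cK_0\subseteq\cK$ contain one member for each inclusion-minimal shadow of a member of $\cK$. Smaller shadows give larger zones, so the zones of $\cK_0$ have the same union as those of $\cK$. Let $K,K'\in\cK_0$ be distinct. Since $K$ is connected and avoids $N[K']$, it lies in $O(K')$ or in $U(K')$. In the second case~\eqref{eq:shadow} gives $O(K')\subseteq O(K)$, contrary to the choice of $\cK_0$. So $K\subseteq O(K')$, and $U(K')$ avoids $N(K)$.

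Let $X_1$ be a component of $U(K)$ and $X_2$ a component of $U(K')$. By (a), $X_2$ avoids $N(X_1)$, so it lies inside $X_1$ or is anticomplete to it. By symmetry, $X_1$ and $X_2$ are equal or anticomplete. This proves (b).
\end{proof}

A frame has \emph{depth $j$} if every $y\in T$ is an end of an induced path with at least $j$ vertices whose other vertices lie outside $N[A]$. Every frame has depth $1$, and a frame of depth $t$ has $T=\emptyset$.

\begin{lemma}\label{lem:nest}
Let $(A,T)$ be a frame of depth $j$, let $X$ be closed in it, and let $T'=N(X)\cap A$. Then $(X,T')$ is a frame of depth $j+1$, and every set that is closed in $(X,T')$ is closed in $(A,T)$.
\end{lemma}
\begin{proof}
For $u\in T'$, take a shortest path from $u$ to $T$ in $G[O(X)\cup\{u\}]$, and let $y\in T$ be its end. All its other vertices lie in $A$. So appending the path that witnesses the depth at $y$ gives an induced path with at least $j+1$ vertices. Apart from $u$, this path avoids $N[X]$.

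Now let $X'$ be closed in $(X,T')$, and let $O'(X')$ be its shadow in that frame. Every vertex of $T'$ has a neighbor in $O(X)\subseteq O(X')$. Each component of $O'(X')$ meets $T'$ and avoids $N[X']$, so it lies in $O(X')$. A vertex of $N(X')\cap A$ lies in $X$ or in $T'$, and in both cases it has a neighbor in $O(X')$.
\end{proof}

A \emph{$c$-pattern} is a pair $(D,J)$ of vertex sets where $D$ is $c$-simple and $|J|\leq c$. For fixed $c$ these can be listed in polynomial time. If $\cost(W)\leq c$, then there is a $c$-pattern with $W\subseteq D$ and $J=D\cap I$.

\begin{lemma}\label{lem:clean}
For each $j\in\{1,\dots,t\}$ there are a constant $c_j$ and a polynomial-time algorithm that, given $G$ and a frame $(A,T)$, outputs a family $\cM_j(A,T)$ of moves on subsets of $A$ with the following property. If the frame has depth $j$, then for every independent set $I$ this family $I$-safely splits $A$ into sets $X$, each of which is a singleton or is closed and satisfies
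\[
\cost\bigl(N(X)\cap(A\cup T)\bigr)\leq c_j.
\]
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=t$ we have $T=\emptyset$, so the empty family works with $c_t=1$. Let $j<t$, and put $c_j=c_{j+1}+M$ with $M$ from Lemma~\ref{lem:sep}. Shadows and zones refer to $(A,T)$.

A \emph{checkpoint} is either $A$ or a component of $U(K)$, where $K$ is a component of $A\setminus(D\cup N[J])$ for some $c_j$-pattern $(D,J)$. There are polynomially many checkpoints, and they are closed by Lemma~\ref{lem:closure}(a). For every checkpoint $X$, put the following moves into $\cM_j(A,T)$.
\begin{enumerate}
\item[(i)] All moves of $\cM_{j+1}(X,N(X)\cap A)$.
\item[(ii)] For every set $X'$ that is $X$ or a child of a move from (i), and every $c_j$-pattern $(D,J)$, the pair $(X',S^*)$, provided that it is a move. Here
\[
S^*=X'\setminus\Bigl(J\cup\bigcup_{K\in\cK}U(K)\Bigr),
\]
and $\cK$ is the family of components of $X'\setminus(D\cup N[J])$.
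\end{enumerate}
This takes polynomial time and does not depend on $I$.

Fix $I$ and assume that $(A,T)$ has depth $j$. We show by induction on $|X|$ that every checkpoint $X$ can be split into sets as in the statement. By Lemma~\ref{lem:nest} and the statement for $j+1$, the moves from (i) split $X$ into singletons and sets $X'$ that are closed in $(A,T)$ and satisfy $\cost(N(X')\cap A)\leq c_{j+1}$. Consider such a set $X'$ with $|X'|\geq2$. If $\cost(N(X')\cap T)\leq M$, then $X'$ is already as required.

Otherwise apply Lemma~\ref{lem:sep} to $X'$ and $N(X')\cap T$, obtaining $y,y'$ and $S$. Choose a $c_j$-pattern with $(N(X')\cap A)\cup S\subseteq D$ and $J=D\cap I$, and define $\cK$ and $S^*$ as in (ii). The set $N[J]\setminus J$ contains no vertex of $I$. So every vertex of $I\cap X'$ lies in $J$ or in a member of $\cK$, and therefore $S^*\cap I=\emptyset$.

Since $N(X')\cap A\subseteq D$, every $K\in\cK$ is a component of $A\setminus(D\cup N[J])$. By Lemma~\ref{lem:closure}(b), every component $X''$ of $X'\cap\bigcup_{K\in\cK}U(K)$ is thus a checkpoint. By Lemma~\ref{lem:closure}(a), we have $N(X'')\cap(A\cup T)\subseteq N(K)$ for some $K\in\cK$. This has two consequences. First, $N(X'')$ contains no vertex of $J\cap X'$, because $K$ avoids $N[J]$. Second, $N(X'')$ does not contain both $y$ and $y'$, because $K$ avoids $S$. In particular $X''\neq X'$.

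Hence the components of $X'\setminus S^*$ are singletons from $J$ and checkpoints smaller than $X'$. As $X'$ is connected, $S^*$ is nonempty. So $(X',S^*)$ is an $I$-safe move from (ii), and the induction hypothesis applies to those of its children that are not singletons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moves}]
Put $c=c_1+2$. Call a set \emph{basic} if it is a component of $V(G)\setminus(D\setminus J)$ for some $c$-pattern $(D,J)$. The components of $G$ are basic. For every basic set $A$, put into $\cM$ all moves of $\cM_1(A,N(A))$. Also add all moves of the form $(X,X\cap(D\setminus J))$, where $X$ is $A$ or a child of one of those moves, and $(D,J)$ is a $c$-pattern.

Fix $I$. We show by induction on $|A|$ that every basic set $A$ with $N(A)\cap I=\emptyset$ can be $I$-safely split into singletons. By Lemma~\ref{lem:clean}, we can split $A$ into singletons and sets $X$ with $\cost(N(X))\leq c_1$. The moves used are $I$-safe, so $N(X)\cap I=\emptyset$.

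Suppose that $|X|\geq2$. As $X$ is connected, there is $v\in X\setminus I$. Choose a $c$-pattern with $N(X)\cup\{v\}\subseteq D$ and $J=D\cap I$. Then $D\setminus J$ contains $N(X)\cup\{v\}$ and avoids $I$. So $(X,X\cap(D\setminus J))$ is an $I$-safe move. Its children are basic sets that are smaller than $A$ and have no neighbor in $I$, and the induction hypothesis applies to them.
\end{proof}

\section{Linear programs and counting: Proofs of Theorems~\ref{thm:xc} and~\ref{thm:fpras}}
Let $\cM$ be the family from Theorem~\ref{thm:moves}. A \emph{piece} is a singleton, a component of $G$, the first entry of a move of $\cM$, or a child of such a move. There are polynomially many pieces.

\begin{proof}[Proof of Theorem~\ref{thm:xc}]
A linear forest $H$ is an induced subgraph of a long enough path. So for the upper bound we may assume that $G$ is $P_t$-free. We use the flow formulation of a dynamic program~\cite{MRC}.

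Introduce a variable $z_{C,S}\geq0$ for every move of $\cM$. For a piece $C$, let $f(C)$ be the sum of the variables of the moves that have $C$ as a child, plus $1$ if $C$ is a component of $G$. The constraints are
\[
\sum_{S:\,(C,S)\in\cM}z_{C,S}\leq f(C)\quad\text{for every piece $C$ with }|C|\geq2,
\qquad
0\leq x_v\leq f(\{v\})\quad\text{for }v\in V(G).
\]

Given an independent set $I$, split the components of $G$ $I$-safely into singletons. Set $z=1$ on the moves used and $z=0$ elsewhere. Every vertex of $I$ ends up as a singleton, so the characteristic vector of $I$ is a feasible choice of $x$.

Conversely, let $(x,z)$ be feasible and let $w\geq0$ be a weight function. Write $\alpha(C)$ for the largest weight of an independent subset of $C$. This function is monotone and additive over components. With $C$ ranging over pieces,
\[
\sum_Cf(C)\alpha(C)=\alpha(V(G))+\sum_{(C,S)\in\cM}z_{C,S}\,\alpha(C\setminus S)\leq\alpha(V(G))+\sum_{|C|\geq2}f(C)\alpha(C).
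\]
Hence $\sum_vw(v)x_v\leq\sum_vw(v)f(\{v\})\leq\alpha(V(G))$. This holds for all $w\geq0$, and $x\geq0$, so $x\in\STAB(G)$.

For the lower bound, let $L$ be the line graph of $K_m$. Then $\STAB(L)$ is the matching polytope of $K_m$, which has extension complexity $2^{\Omega(m)}$ for even $m$~\cite{Rothvoss}. If $H$ is a forest but not a linear forest, then it contains an induced claw, so $L$ is $H$-free.

If $H$ has a cycle, put $s=|V(H)|$ and replace every edge $uv$ of $L$ with a path $u=a_0,a_1,\dots,a_{2s},v$. The resulting graph $L'$ has $\Oh(m^3)$ vertices and girth larger than $s$, so it is $H$-free. The equations $x_{a_i}+x_{a_{i+1}}=1$, for $0\leq i<2s$ on all these paths, define a face of $\STAB(L')$. On this face $x_{a_{2s}}=x_u$, and the face projects onto $\STAB(L)$. Taking faces and projections does not increase the extension complexity.
\end{proof}

A \emph{DNNF circuit} is a Boolean circuit with $\wedge$- and $\vee$-gates whose inputs are literals and constants, and in which the subcircuits feeding any $\wedge$-gate use pairwise disjoint sets of variables.

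\begin{theorem}[Meel and de Colnet~\cite{MdC}]\label{thm:dnnf}
There is an FPRAS for the number of satisfying assignments of a given DNNF circuit.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fpras}]
Take a Boolean variable $x_v$ for every vertex. Put $g_{\{v\}}=x_v\vee\neg x_v$. For a piece $C$ with $|C|\geq2$, put
\[
g_C=\bigvee_{S:\,(C,S)\in\cM}\Bigl(\bigwedge_{v\in S}\neg x_v\ \wedge\bigwedge_{C'\text{ a child of }(C,S)}g_{C'}\Bigr).
\]
The output is the conjunction of the gates $g_C$ over the components $C$ of $G$. This is a DNNF circuit of polynomial size. The children of a move are pairwise anticomplete, so every satisfying assignment encodes an independent set. By Theorem~\ref{thm:moves}, every independent set is encoded by one.

To prescribe the size, make all conjunctions binary and replace each gate with $n+1$ copies. The $k$-th copy accepts those assignments of the variables of the gate that satisfy it and have exactly $k$ true variables. A copy of a conjunction is a disjunction over the ways of writing $k$ as a sum of two numbers, so the result is again a DNNF circuit.

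Finally, write $\lambda_v=p_v/q_v$ with integers $p_v\geq0$ and $q_v\geq1$. Give each vertex $v$ a private block of new variables, encoding an integer $u_v\geq0$ in binary and long enough to represent $p_v$ and $q_v$. Replace the literal $x_v$ with $x_v\wedge[u_v<p_v]$, and the literal $\neg x_v$ with $\neg x_v\wedge[u_v<q_v]$. A comparison with a fixed integer has a DNNF circuit of linear size. The number of satisfying assignments is now the required sum multiplied by $\prod_vq_v$, and Theorem~\ref{thm:dnnf} applies.
\end{proof}

\section{Conclusion}
Our proof does not extend as it stands to graphs that exclude a subdivided claw. Case~2 of Lemma~\ref{lem:heavy} produces only permutation graphs, and the claw with every edge subdivided once is not a permutation graph. Small formulations are impossible for those classes by Theorem~\ref{thm:xc}, but Theorem~\ref{thm:anti} may still hold for them. It would also be good to have explicit exponents.

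In Theorem~\ref{thm:fpras} we count only approximately, because the moves may generate the same independent set in many ways. We expect that this can be overcome.

\begin{conjecture}
For every fixed $t$, the independent sets of a $P_t$-free graph can be counted exactly in polynomial time.
\end{conjecture}

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:sample}}\label{app}
Let $\rho$ be such that every coloring of the pairs from $\{1,\dots,\rho\}$ with $h^2+1$ colors has a monochromatic set of size $\max(m,2t)$. Put
\[
\varepsilon=\frac1{3\rho^3},\qquad\delta=\frac\varepsilon h,\qquad R=\left\lceil\max\left(3\rho^2,\frac{2t}{\delta^2}\right)\right\rceil,\qquad r=2R,
\]
and choose $p\geq2$ with $\frac{\delta^2}2\binom p2>tp$. All families $\cT_i$ are nonempty, and we may assume that $I\neq\emptyset$.

Call a probability distribution on $\bigcup_i\cT_i$ \emph{balanced} if each family has mass at most $1/R$. Balanced distributions form a nonempty compact convex set. By the minimax theorem, one of the following two cases holds.

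\paragraph{Case 1: for some balanced distribution, every $x\in I$ has a neighbor in the random set with probability at most $\varepsilon$.}
Sample $T_1,\dots,T_\rho$ independently. Whenever some vertex of $I$ has neighbors in both $T_i$ and $T_j$, where $i<j$, let $x_{ij}$ be the first such vertex. It is independent of the other samples. So with probability at least $1-\rho^2/R-\rho^3\varepsilon>0$, the samples come from distinct families and no $x_{ij}$ has a neighbor in a third sample. Fix such an outcome, and enumerate the vertices of each $T_i$.

Give the pair $i<j$ the color \emph{none} if $x_{ij}$ is undefined. Otherwise give it a color $(a,b)$ such that $x_{ij}$ is adjacent to the $a$-th vertex of $T_i$ and to the $b$-th vertex of $T_j$. A monochromatic set of color \emph{none} proves the lemma.

So suppose that $2t$ indices are monochromatic in a color $(a,b)$. Take the $a$-th vertices of the first $t$ corresponding sets and the $b$-th vertices of the last $t$. These vertices are pairwise nonadjacent. List them so that the two halves alternate, and join consecutive ones through the vertices $x_{ij}$. This gives an induced path with more than $t$ vertices, a contradiction.

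\paragraph{Case 2: for some distribution $\mu$ on $I$, the expectation of $\mu(N(T)\cap I)$ exceeds $\varepsilon$ under every balanced distribution of $T$.}
Then fewer than $R$ families have a member $T$ with $\mu(N(T)\cap I)\leq\varepsilon$. So we can fix $R$ families in which every member contains a vertex $w$ with $\mu(N(w)\cap I)\geq\delta$.

Sample $x_1,\dots,x_p$ independently from $\mu$. Say that the family $\cT_i$ \emph{realizes} a pair $\{a,b\}$ of indices if some vertex of $W_i$ is adjacent to $x_a$ and $x_b$, and to no $x_c$ with $c\notin\{a,b\}$. Condition on the other $p-2$ samples. By the hypothesis of the lemma, some member of $\cT_i$ is anticomplete to them. It contains a vertex $w$ with $\mu(N(w)\cap I)\geq\delta$. Hence each of the $R$ families realizes each pair with probability at least $\delta^2$.

Fix an outcome with at least $\delta^2R\binom p2$ realizations. Since $R\geq2t/\delta^2$, at least $\frac{\delta^2}2\binom p2>tp$ pairs are each realized by $t$ or more families. These pairs form a graph on $p$ indices. It has a subgraph of minimum degree greater than $t$, and so it has a path with $t$ edges.

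Assign distinct realizing families to the edges of this path, and take a witnessing vertex for each edge. The witnesses are pairwise nonadjacent, and each is adjacent to exactly the two samples of its edge. Any two indices on the path are distinguished by one of its edges, so their samples are distinct. These samples and the witnesses form an induced path with $2t+1$ vertices. This contradiction completes the proof. \qed

\end{document}
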